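\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[a4paper]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\dom}{\mathrm{dom}}
\newcommand{\hi}{\mathtt{hi}}
\newcommand{\lo}{\mathtt{lo}}
\newcommand{\evin}{\mathtt{in}}
\newcommand{\evout}{\mathtt{out}}
\newcommand{\evat}{\mathtt{at}}
\newcommand{\tw}{\mathrm{tw}}

\title{Subexponential Exact Treewidth\\ and Counting of Vertex Orderings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study exact algorithms for problems that ask for an ordering of $n$ vertices. The best published bounds we know of are $O(4.383^n)$ for {\sc Bandwidth} and $O(1.7347^n)$ for {\sc Treewidth}. The recent subexponential algorithms for {\sc 3-SAT} do not improve them directly, because an ordering takes $\Theta(n\log n)$ bits to write down.

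We show that the treewidth of every graph, together with an optimal tree decomposition, can be computed deterministically in $2^{o(n)}$ time. Within the same bound the method counts the linear extensions of any poset and the orderings of given bandwidth of any connected graph. The main step describes the parts of a coarse ordering into $t$ buckets with $O(\log\log t)$ bits per vertex instead of $\log t$. The proofs are self-contained.
\end{abstract}

\section{Introduction}

This paper is about exact algorithms for three ordering problems. Let $G=(V,E)$ be an undirected graph with $n$ vertices. A bijection $\pi:V\to\{1,\ldots,n\}$ is a {\em $b$-ordering} if $|\pi(u)-\pi(v)|\le b$ for all $uv\in E$, and {\sc Bandwidth} asks for the least $b$ that admits one. {\sc Treewidth} asks for the least $k=\tw(G)$ such that $G$ has a tree decomposition with bags of size at most $k+1$. Equivalently, the vertices can be eliminated in some order, each time turning the neighborhood into a clique, so that every vertex has at most $k$ neighbors when its turn comes. The third problem is to count the {\em linear extensions} of a poset with $n$ elements.

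Let us recall what is known. Feige and Kilian~\cite{feige} solved {\sc Bandwidth} in $O^*(10^n)$ time.\footnote{The notation $O^*$ suppresses polynomial factors. Logarithms are binary.} Cygan and Pilipczuk reached $O(4.83^n)$~\cite{cp} and later $O(4.383^n)$~\cite{cp2}. {\sc Treewidth} is NP-hard~\cite{acp}. Fomin, Kratsch, Todinca and Villanger~\cite{fktv} broke the $2^n$ barrier for it, and Fomin and Villanger~\cite{fv} reached $O(1.7347^n)$. Counting linear extensions is \#P-complete~\cite{bw}. Dynamic programming solves it in $O^*(2^n)$ time, and the improvements we know of, such as Kozma's for two-dimensional posets~\cite{kozma}, only lower the base. In October 2026 OpenAI~\cite{openai} and Anthropic~\cite{anthropic} announced subexponential algorithms for {\sc \#3-SAT}. Problems with global constraints do not automatically follow (see~\cite{gaspers}), but subexponential algorithms have since been found for Hamiltonicity and for {\sc Set Cover} with small sets~\cite{cmz,elsx,kkn}.

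We compute treewidth, count linear extensions and count $b$-orderings in $2^{o(n)}$ time (Theorem~\ref{t:main}). We know of no earlier subexponential algorithm for the first two problems on arbitrary inputs. The hidden constants are enormous, and we do not know how to extend the method to {\sc Cutwidth} or {\sc Minimum Fill-in}.

Our starting point is the plan of~\cite{cp}: place the vertices coarsely, and finish by dynamic programming. We use a constant number $t$ of buckets, so the dynamic programs for all possible buckets can be tabulated cheaply. It remains to sum over the coarse placements. Naming the buckets takes $n\log t$ bits, while the summation method saves only a small power of $\log t$. We close this gap by showing that $O(n\log\log t)$ bits, computed by a circuit of linear size, tell the tables all they need. {\sc Treewidth} has a further obstacle, since a vertex may enter the bags anew on every branch of the decomposition. We handle it with buckets of two very different sizes. Section~\ref{s:alg} describes the algorithm and Section~\ref{s:time} bounds its running time.

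Several ingredients are borrowed. The color order is from~\cite{cp}. The fingerprints of Section~\ref{s:first} follow Kleitman and Winston~\cite{kw}, and related container arguments are used in~\cite{kkn}. Fast evaluation of tensor networks is the method of~\cite{anthropic,openai}, which we know through the accounts in~\cite{majdoddin,molter}. Section~\ref{s:second} and Lemma~\ref{l:small} are a weak form of their results and we claim no novelty for them. We prove them because we need to use them on several scales at once.

\section{The algorithm}\label{s:alg}

We first express each problem by {\em bucket sums}, which are then evaluated in two phases. The first phase generates circuits that pass short descriptions of the buckets to precomputed tables. The second phase sums over the inputs of each circuit.

The parameters $s,t,\ldots$ are constants, and $n$ is assumed large in terms of them. The notation $O_c(\cdot)$ hides dependence on these constants, while plain $O(\cdot)$ hides absolute constants. Adjacency and components in a directed graph refer to the underlying undirected graph. We use the standard fact that the number of ones among $m$ bits is computed by a circuit of size $O(m)$.

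\subsection{Preparation: bucket sums}

\begin{definition}\label{d:system}
A {\em $t$-bucket system} consists of a directed graph $H$, whose $N$ vertices are called {\em items}, and functions $f_1,\ldots,f_t$ from sets of items to nonnegative integers of polynomial length. An {\em assignment} is a partial function $\phi:V(H)\to\{1,\ldots,t\}$ such that $\phi(u)\le\phi(v)$ for every arc $uv$ with $u,v\in\dom(\phi)$. Its {\em buckets} are $A_i=\phi^{-1}(i)$ and its {\em score} is $\prod_i f_i(A_i)$.

Each bucket is declared {\em free} or {\em tested}. A free bucket has $f_i\equiv1$. A tested bucket satisfies the following conditions.
\begin{enumerate}
\item $f_i(A)=0$ whenever $|A|>8N/t$.
\item\label{d:types} For every constant $L$, a polynomial-time rule gives each connected set of fewer than $L$ items one of polylogarithmically many {\em types}, with the following property. Let $|A|\le 8N/t$, and let $B$ arise from $A$ by deleting some components of $H[A]$ with fewer than $L$ items each. Then $f_i(A)$ can be computed in $O^*(2^{O(N/t)})$ time from $B$ and the numbers of deleted components of each type.
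\end{enumerate}
\end{definition}

Suppose that the items carry labels from a set of polylogarithmic size, and that $f_i(A)$ can be computed in $O^*(2^{O(|A|)})$ time from the labeled graph $H[A]$ given up to isomorphism. Then Point~\ref{d:types} holds, with isomorphism classes as types. This covers all scores below but one.

\begin{definition}
A {\em bucket sum} consists of $O_c(1)$ bucket systems, each with at least $n$ and at most $O_c(n)$ items, and a Boolean circuit of size $O_c(n)$. The circuit reads one assignment for each system and $O_c(n)$ further bits. The {\em value} is the sum, over all accepted inputs, of the product of the scores.
\end{definition}

\begin{lemma}\label{l:le}
For every $t$, the number of linear extensions of an $n$-element poset is the value of a bucket sum with one $t$-bucket system on $n$ items.
\end{lemma}

\begin{proof}
Let $H$ have an arc $uv$ whenever $u<v$. Split the $n$ positions into $t$ intervals of nearly equal lengths $n_i$. Let $f_i(A)$ be the number of topological orders of $H[A]$ if $|A|=n_i$, and $0$ otherwise. It is computed by dynamic programming over subsets. A linear extension is the same as an assignment with buckets of sizes $n_i$ together with a topological order of each bucket.
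\end{proof}

\begin{lemma}\label{l:bw}
Let $G$ be connected. If $b\le n/\log^2n$, its $b$-orderings can be counted in $2^{O(n/\log n)}$ time. Otherwise, for all $d$ and $t$, their number is the total of $O^*((8d+3)^{n/d})$ bucket sums, each with one $t$-bucket system on at most $(4d+1)n$ items.
\end{lemma}

\begin{proof}
The first case is Saxe's method~\cite{saxe}. The $b$ vertices on each side of a cut in a $b$-ordering determine the edges crossing it. As $G$ is connected, they determine the prefix before the cut. So only $n^{O(b)}$ sets can be prefixes. We run a dynamic program over these sets and the order of their last $b$ vertices.

In the second case, split the positions into $O(\log^2n)$ consecutive {\em segments} of length $b+1$, the last one possibly shorter. The {\em color order} of~\cite{cp} sorts positions first by their offset within a segment and then by segment. An edge has length at most $b$ iff its ends lie in one segment, or they lie in neighboring segments and the end in the higher segment comes first in the color order.

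Take a maximal set $Q$ of vertices with pairwise distances greater than $2d$. Balls of radius $d$ around them are disjoint, so $|Q|\le n/d$. The set $Q$ can be ordered so that every member but the first is within distance $4d+1$ of an earlier one. Segments of adjacent vertices differ by at most one, so there are $O^*((8d+3)^{n/d})$ possibilities for the segments of $Q$. Fix one. Each vertex now has at most $4d+1$ possible segments, and each member of $Q$ has exactly one.

The items are the possible pairs $(v,j)$, labeled by the segment $j$. For every edge $uv$ we add the arcs from $(v,j+1)$ to $(u,j)$, and arcs in both directions between $(u,j)$ and $(v,j')$ when $|j-j'|\ge2$. A $b$-ordering is then a choice of one item per vertex, together with a topological order of the chosen items whose sequence of labels is the sequence of segments in the color order. The circuit checks that each vertex has one chosen item. We split the color order into $t$ nearly equal intervals, and let $f_i(A)$ count the topological orders of $H[A]$ with the label sequence of the $i$-th interval.
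\end{proof}

\subsection{Preparation: certificates for treewidth}

Components of $G$ can be treated separately, so let $G$ be connected, and fix $k$. Call a connected set $C\subseteq V$ {\em good} if $|N_G(C)|\le k$ and, for some $v\in C$, all components of $G[C\setminus\{v\}]$ are good. This can be decided in $O^*(2^{|C|})$ time.

Unfolding the recursion gives a rooted tree on $C$ in which the subtree of each vertex $v$ is a good set $C_v$. The bags $\{v\}\cup N_G(C_v)$ form a tree decomposition of $G[C\cup N_G(C)]$ of width at most $k$, whose root bag contains $N_G(C)$. Conversely, if $\tw(G)\le k$, then $V$ is good: always choose as $v$ the last vertex of $C$ in an optimal elimination ordering (cf.~\cite{acp}).

We will cut off the small subtrees and describe the rest along a tree of constant size. Fix $s\ge2$. A {\em skeleton} is a tree $S$ with at least one edge and at most $2s$ nodes, with edges oriented arbitrarily. Let $S^*$ be $S$ with every edge subdivided once. We regard the vertices of $S^*$ as the nodes and the edges of $S$.

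A {\em placement} is a set $X\subseteq V$ together with a nonempty connected set $\sigma(v)\subseteq V(S^*)$ for each $v\in V$. For $v\notin X$ we require $\sigma(v)$ to consist of a single edge of $S$. The {\em events} of an edge $p=(a,a')$ of $S$ are:
\begin{enumerate}
\item $\evin(u)$, for $u\in X$ with $p\in\sigma(u)$ and $a\notin\sigma(u)$;
\item $\evout(u)$, for $u\in X$ with $p\in\sigma(u)$ and $a'\notin\sigma(u)$;
\item $\evat(u)$, for $u\notin X$ with $\sigma(u)=\{p\}$.
\end{enumerate}
Let $H_0$ be the directed graph on all $3n$ such symbols with the arcs $\evin(u)\to\evout(u)$ and, for every ordered pair $u,v$ of adjacent vertices, the arcs
$$\evin(u)\to\evout(v),\quad \evin(u)\to\evat(v),\quad \evat(u)\to\evout(v),\quad \evat(u)\to\evat(v).$$
A {\em schedule} partitions a set of events into a sequence of {\em steps}, so that no arc leads from a later step to an earlier one. Each step is one $\evin$ event, one $\evout$ event, or a set of $\evat$ events. In a schedule of all events of $p$, the {\em current bag} starts as $\{u\in X: a,p\in\sigma(u)\}$. The event $\evin(u)$ adds $u$ to it and $\evout(u)$ removes $u$.

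\begin{definition}\label{d:cert}
A {\em certificate} is a skeleton with a placement such that:
\begin{enumerate}
\item\label{c:good} every component of $G-X$ is good;
\item\label{c:meet} $\sigma(u)\cap\sigma(v)\ne\emptyset$ for every $uv\in E$;
\item\label{c:node} $|\{u\in X:a\in\sigma(u)\}|\le k+1$ for every node $a$ of $S$;
\item\label{c:edge} the events of each edge of $S$ have a schedule in which the current bag never has more than $k+1$ vertices.
\end{enumerate}
\end{definition}

\begin{lemma}\label{l:cert}
If a certificate exists, then $\tw(G)\le k$. If $\tw(G)\le k$, then there is a certificate in which every component of $G-X$ has at most $n/s$ vertices.
\end{lemma}

\begin{proof}
Take a certificate. Give each node $a$ the bag $\{u\in X:a\in\sigma(u)\}$, and subdivide each edge $p=(a,a')$ by the sequence of its current bags. If $u\in X$ and $p\in\sigma(u)$, then $u$ occupies a nonempty interval of this sequence. The interval contains the first bag iff $a\in\sigma(u)$, and the last bag iff $a'\in\sigma(u)$. Hence the bags containing $u$ form a subtree.

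Let $u,v\in X$ be adjacent. By Point~\ref{c:meet} they share a node or an edge of $S$. In the latter case neither leaves before the other enters. In both cases they share a bag, so we have a tree decomposition of $G[X]$.

Let $C$ be a component of $G-X$. By Point~\ref{c:meet} all its vertices are placed on one edge $p$, and $p\in\sigma(u)$ for all $u\in N_G(C)$. The arcs force all events of $C$ into one step, during which the current bag contains $N_G(C)$. We attach to this bag the decomposition given by the goodness of $C$. This proves $\tw(G)\le k$.

Now let $\tw(G)\le k$, and take the rooted tree $T$ witnessing that $V$ is good. Put $X=\{v:|C_v|>n/s\}$. The components of $G-X$ are the sets $C_w$ with $w\notin X$ and the parent of $w$ in $X$. They are good and have at most $n/s$ vertices, and $N_G(C_w)$ lies in the bag of that parent. The bags of $T[X]$ form a tree decomposition of $G[X]$. If it has only one bag, duplicate it. Fewer than $s$ vertices of $T[X]$ are childless, so suppressing the nodes of degree two yields a skeleton $S$.

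For an edge $p=(a,a')$, let $B_1,\ldots,B_m$ be the bags along its path, including those of $a$ and $a'$. For $u\in X$, let $\sigma(u)$ consist of the nodes whose bag contains $u$ and the edges whose path has a bag containing $u$. For each component $C$ of $G-X$, choose an edge $p$ and a bag $B_j\supseteq N_G(C)$ on its path, and place $C$ on $p$. Points~\ref{c:good}--\ref{c:node} hold.

To schedule $p$, go through $j=1,\ldots,m$. Perform first the $\evin$ events of vertices whose first bag is $B_j$, then one step for each component that chose $B_j$, and then the $\evout$ events of vertices whose last bag is $B_j$. The current bag stays within $B_j$. Two adjacent vertices of $X$ that both occur on the path share some $B_j$, by the Helly property of subtrees. So the arcs between $\evin$ and $\evout$ events are respected. The remaining arcs are respected by the choice of the bags for the components.
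\end{proof}

\begin{lemma}\label{l:tw}
For all $s\ge2$ and $t\ge4$ one can construct polynomially many bucket sums, one of which is positive iff $\tw(G)\le k$. Each has one $s$-bucket system on $n$ items and at most $2s$ $t$-bucket systems on at most $2^{4s}n$ items each.
\end{lemma}

\begin{proof}
We guess the skeleton. The further bits of the bucket sum encode a placement. The circuit checks that it is valid, that it satisfies Point~\ref{c:node}, and that the assignments have the domains stated below. All scores below are $0$ or $1$, and tested buckets above the size limit score $0$.

For Point~\ref{c:good} we use $s$ buckets. The graph is $G$ with arcs in both directions, and the domain is $V\setminus X$. Every bucket is then a union of components of $G-X$. We put $f_i(A)=1$ if all components of $G[A]$ are good, and the type of a set tells whether it is good. Components of size at most $n/s$ can be packed greedily into $s$ buckets of size at most $2n/s$.

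For Point~\ref{c:meet} we use $t$ buckets. The items are the pairs $(v,\tau)$ with $\tau\subseteq V(S^*)$, and the domain is $\{(v,\sigma(v)):v\in V\}$. We join $(u,\tau)$ and $(v,\tau')$ in both directions if $uv\in E$ and $\tau\cap\tau'=\emptyset$. We put $f_i(A)=1$ if $H[A]$ has no arcs. Two joined items in the domain would share a bucket and give score $0$. If there are none, the domain can be spread evenly over the buckets.

For Point~\ref{c:edge} we use one $t$-bucket system on $H_0$ for each edge $p$, with the events of $p$ as the domain. We guess which buckets are free, and numbers $m_i\le k+1$. The circuit checks that free buckets contain only $\evat$ events. It also checks that $m_i$ equals the size of the initial bag, plus the number of $\evin$ events, minus the number of $\evout$ events in the buckets before $i$. For a tested bucket, $f_i(A)=1$ if $A$ has a schedule in which this count, started from $m_i$, never exceeds $k+1$. This is decided in $O^*(3^{|A|})$ time.

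Concatenating these schedules, with each free bucket as one step, gives Point~\ref{c:edge}. Conversely, take a schedule as in Point~\ref{c:edge}, and let $N=3n$. Make each step with more than $4N/t$ events a free bucket. Group the other steps consecutively, closing a group once it has at least $4N/t$ events, or before a free bucket, or at the end. This gives at most $3t/4+1\le t$ buckets, and the tested ones have at most $8N/t$ events. The claim now follows from Lemma~\ref{l:cert}.
\end{proof}

\subsection{First phase: generating circuits}\label{s:first}

Fix a $t$-bucket system with $t$ large, and let $\Delta=\lceil\log^2t\rceil$. The {\em fingerprint} of an assignment $\phi$ is the pair of sets recorded by the following two passes.
\begin{enumerate}
\item Set $\hi(u)=t$ for every item $u$. For $i=1,\ldots,t$, go through all items $v$ in a fixed order and examine the set of in-neighbors $u$ of $v$ with $\hi(u)>i$. If this set has more than $\Delta$ elements and $\phi(v)=i$, record $(v,i)$ and set $\hi(u)=i$ for all its elements.
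\item Set $\lo(u)=1$ for every item $u$. Proceed symmetrically for $i=t,\ldots,1$, examining the out-neighbors $u$ of $v$ with $\lo(u)<i$.
\end{enumerate}
From the fingerprint alone we can replay both passes. So it determines the final values $\lo,\hi$ and all examined sets. Let $\Lambda_i(v)$ be the union of those of the two sets examined for $(v,i)$ that have at most $\Delta$ elements. Thus $\Lambda_i(v)$ is a list of at most $2\Delta$ neighbors of $v$.

\begin{lemma}\label{l:finger}
All fingerprints lie in a family that can be listed in $O^*(2^{O(N/\log t)})$ time. For each of them:
\begin{enumerate}
\item a circuit of size $O_c(N)$ tests whether a partial function is an assignment with this fingerprint;
\item\label{f:list} if $\phi$ is such an assignment, $u,v\in A_i$ are adjacent and $i\notin\{\lo(u),\hi(u)\}$, then $u\in\Lambda_i(v)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $i$ increases in the first pass, each $\hi(u)$ changes at most once. So this pass records at most $N/\Delta$ pairs, and the same holds for the second. There are at most $(et\Delta)^{2N/\Delta}=2^{O(N/\log t)}$ possibilities.

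Discard those in which the replay records a pair whose set has at most $\Delta$ elements. A partial function produces the given records iff, for every examined set with more than $\Delta$ elements, $\phi(v)=i$ holds exactly when $(v,i)$ is recorded in that pass. These are conditions on single items. If they hold and $\phi(v)=i$, then
\begin{equation}\label{e:hi}
\text{every in-neighbor $u\notin\Lambda_i(v)$ of $v$ has $\hi(u)\le i$,}
\end{equation}
and every out-neighbor $u\notin\Lambda_i(v)$ has $\lo(u)\ge i$.

An assignment satisfies $\lo(u)\le\phi(u)\le\hi(u)$ on its domain. Given these inequalities, by~(\ref{e:hi}) we only need to check the arcs $uv$ with $u\in\Lambda_{\phi(v)}(v)$. This gives the circuit. In Point~\ref{f:list} we have $\lo(u)<i<\hi(u)$, so it follows from~(\ref{e:hi}) and its symmetric version.
\end{proof}

Fix a fingerprint. Let $Z$ be the set of items that occur in more than $2t\Delta^2$ lists, so $|Z|\le N/\Delta$. We guess the restriction of $\phi$ to $Z$, in $2^{O(N/\log t)}$ ways. Let $P_i$ consist of the items $u$ with $i\in\{\lo(u),\hi(u)\}$ and the items $u\in Z$ with $\phi(u)=i$. These sets are known from the guesses, and $\sum_i|P_i|\le3N$. An item of $A_i$ is {\em pinned} if it belongs to $P_i$.

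\begin{lemma}\label{l:cluster}
For every assignment consistent with the guesses, each bucket $A_i$ can be partitioned into {\em loose components} and rooted {\em clusters} so that:
\begin{enumerate}
\item loose components are components of $H[A_i]$ with fewer than $\Delta$ items;
\item every cluster has a pinned root or at least $\Delta$ items;
\item all loose components and clusters come from lists of $O_c(N)$ candidates, computable in polynomial time from the guesses, and for given $i$, root and size $m$ there are at most $(8\Delta)^m$ candidate clusters;
\item whether a candidate occurs depends on the values of $\phi$ on $O_c(1)$ fixed items.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $F$ be the graph joining each $v$ to the elements of $\Lambda_i(v)\setminus Z$, for all $i$. Its maximum degree is $O_c(1)$. By Lemma~\ref{l:finger}, it contains every edge inside a bucket that has an unpinned end.

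Call a component of $H[A_i\setminus P_i]$ a {\em piece}. A piece is {\em small} if it has fewer than $\Delta$ items, and {\em large} otherwise. A small piece with no neighbor in $A_i\cap P_i$ is a loose component. Every other small piece is given to its first neighbor in $A_i\cap P_i$. Each pinned item, with the at most $2\Delta$ pieces given to it, forms a cluster rooted at this item.

In each large piece we choose a maximal set of {\em centers} at pairwise distances greater than $2\Delta$, measured within the piece. To do this locally, fix in advance a coloring with $O_c(1)$ colors in which items within distance $2\Delta$ in $F$ get different colors, and choose centers greedily, color by color. Give each item of the piece to its nearest center, breaking ties by the fixed order of the items. The resulting sets are the remaining clusters, rooted at their centers. Each is connected, has radius at most $2\Delta$, and contains the ball of radius $\Delta$ around its center. So it has at least $\Delta$ and at most $O_c(1)$ items.

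Every decision above depends only on a ball of bounded radius in $F$. Loose components are connected sets of bounded size in $F$. A cluster is connected and its non-root items are unpinned, so it has a rooted spanning tree in which every child lies in the list $\Lambda_i$ of its parent. There are at most $4^m$ ordered trees on $m$ vertices, and at most $2\Delta$ choices for each child. This gives the bound $(8\Delta)^m$.
\end{proof}

The following lemma is the central step.

\begin{lemma}\label{l:compile}
In $O^*(2^{O(N/\log t)})$ time one can list circuits of size $O_c(N)$ with the following properties. Each circuit accepts or rejects a partial function $\phi$. For every tested bucket $i$ it outputs a string $y_i$ of fixed length, and it comes with a table $g_i$.
\begin{enumerate}
\item Only assignments are accepted, each by at most one circuit. Every assignment of nonzero score is accepted.
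\item If $\phi$ is accepted, then $g_i(y_i)=f_i(A_i)$.
\item\label{p:len} $|y_i|=O(N\log t/t)$ and $\sum_i|y_i|=O(N\log\log t)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The circuit verifies the fingerprint, the values on $Z$, and the bounds $|A_i|\le8N/t$ for tested buckets. It computes an indicator bit for each candidate of Lemma~\ref{l:cluster}. The numbers of loose components of each type take polylogarithmically many bits, and we put them into $y_i$. It remains to encode the clusters.

Let $\rho_i=\log\max\{1,t|P_i|/N\}$, so $\rho_i\le\log t$. To a candidate cluster $K$ of bucket $i$ with root $v$ we give the {\em price}
$$\pi(K)=|K|\lceil\log(16\Delta)\rceil+\begin{cases}\lceil\rho_i\rceil&\text{if }v\in P_i,\\ \lceil\log t\rceil&\text{otherwise.}\end{cases}$$
Summing over the candidates of bucket $i$ gives
\begin{equation}\label{e:kraft}
\sum_K2^{-\pi(K)}\le\Big(|P_i|2^{-\rho_i}+\frac Nt\Big)\sum_{m\ge1}2^{-m}\le\frac{2N}t.
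\end{equation}
A cluster with an unpinned root has at least $\Delta\ge\lceil\log t\rceil$ items. Hence the clusters that actually occur in a tested bucket $i$ have total price at most
\begin{equation}\label{e:price}
w_i=\frac{8N}t\big(\lceil\log(16\Delta)\rceil+2+\rho_i\big).
\end{equation}
We have $w_i=O(N\log t/t)$. Since $\rho_i\le t|P_i|/N$ and $\sum_i|P_i|\le3N$, we also have $\sum_iw_i=O(N\log\log t)$.

Split the candidates of each tested bucket into groups of $\gamma$, the last one possibly smaller. For each group we guess the total price $w$ of its occurring clusters, keeping only guesses that respect~(\ref{e:price}). The number of subsets of a group with total price $w$ is at most
$$2^w\prod_K\big(1+2^{-\pi(K)}\big)\le2^{\,w+2\sum_K2^{-\pi(K)}},$$
where $K$ ranges over the group. So the occurring subset has a code of at most $w+2\sum_K2^{-\pi(K)}+1$ bits. A circuit of constant size verifies $w$ and computes this code, which we append to $y_i$.

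Prices are $O_c(1)$ and there are $O_c(N)$ candidates. We can therefore choose the constant $\gamma$ so that there are at most $N/t$ groups and at most $2^{N/t}$ guesses in total. By~(\ref{e:kraft}), $|y_i|\le w_i+O(N/t)$, which proves Point~\ref{p:len}. Everything guessed is a function of $\phi$, so no assignment is accepted twice.

The string $y_i$ determines the union of the clusters and the numbers of loose components of each type. By Definition~\ref{d:system}, we can compute $f_i(A_i)$ from it. We run this computation, with its time limit, on all strings of length $|y_i|$, and so fill the table $g_i$ in $O^*(2^{O(N\log t/t)})$ time. Entries for strings that never occur are irrelevant.
\end{proof}

\subsection{Second phase: splitting networks}\label{s:second}

\begin{definition}
A {\em network} consists of {\em nodes} and {\em wires}. A wire carries one bit, and it either joins two nodes or {\em dangles} from one. Each node has a table that gives a rational number for every setting of its wires. The {\em value} of the network is the sum, over all settings of the non-dangling wires, of the product of the table entries. It is a function of the dangling bits.
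\end{definition}

We partition the nodes into {\em sites} and give them nonnegative {\em weights}. A wire between different sites is a {\em cross wire}. A network is {\em $(M,W,\delta)$-spread} if it has at most $M$ cross wires and total weight at most $W$, and every site meets at most $\delta M$ cross wires and has weight at most $\delta W$. Our aim is to write a network as a sum of networks with fewer cross wires.

Consider two wires on the diagonals of a rectangle. Let $w,x$ be the bits at their ends in the top row and $y,z$ those in the bottom row, from left to right. The Pl\"ucker relation gives the following identity, easily checked on bits:
\begin{equation}\label{e:pl}
[w=z][x=y]=[w=y][x=z]+(x-w)(y-z).
\end{equation}
The first term on the right factors across the columns and the second across the rows. Take $\lambda$ wires on each diagonal, which we call a {\em bundle}, and multiply $\lambda$ copies of~(\ref{e:pl}). The result is $\sum_{j=0}^\lambda T_j$, where $T_j$ is the sum of the products that use the first term exactly $j$ times.

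\begin{lemma}\label{l:rank}
As a matrix indexed by the top bits and the bottom bits, $T_j$ has rank at most $2^\lambda3^j$. As a matrix indexed by the left bits and the right bits, it has rank at most $2^\lambda3^{\lambda-j}$.
\end{lemma}

\begin{proof}
Across the rows, the second term of~(\ref{e:pl}) is a $4\times4$ matrix of rank one. Extend a vector $u$ spanning its image to a basis of $\mathbb Q^4$. The image of $T_j$ lies in the span of those tensor products of basis vectors in which at most $j$ factors differ from $u$. Their number is $\sum_{i\le j}\binom\lambda i3^i\le2^\lambda3^j$. The other bound is symmetric.
\end{proof}

\begin{lemma}\label{l:round}
Let $q\ge2^{15}$ be a power of two, let $\lambda\ge100$, and let $M$ be large in terms of $q$ and $\lambda$. An $(M,W,q^{-13})$-spread network is the sum of at most $(\lambda+1)^{M/\lambda}$ networks, each of which is $(0.95M,W+8M,8/q)$-spread and has at most $q$ sites. Each is constructed in polynomial time. Old nodes keep their tables, weights and dangling wires. Every new node has degree at most $5\lambda$ and weight equal to its degree.
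\end{lemma}

\begin{proof}
Put $\delta=q^{-13}$ and map the sites at random to the cells of a $q\times q$ grid. The number of wires between two given distinct cells has mean at most $2M/q^4$. Its variance is at most $2\delta M^2$, since a cross wire shares a site with at most $2\delta M$ cross wires. The weight of a row or column has mean at most $W/q$ and variance at most $\delta W^2$. By Chebyshev's inequality, the following holds with probability at least $1-10^4/q-2q^{-10}>0$: any two distinct cells are joined by at most $2.01M/q^4$ wires, and every row and column has weight at most $2W/q$. Only $4$-wise independence is used, so such a map is found in polynomial time.

Two cells in different rows and columns form a diagonal of exactly one rectangle. We add dummy wires until each diagonal has exactly $\lambda\lceil2.01M/(\lambda q^4)\rceil$ wires. A dummy wire joins two new nodes with table $[x=0]$, so it does not change the value. Now divide the diagonal wires of each rectangle into bundles. There are at most $0.51M/\lambda$ bundles, and each row or column meets at most $1.02M/(\lambda q)$ of them.

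Replace each bundle by $\sum_jT_j$ and expand the product. This gives at most $(\lambda+1)^{M/\lambda}$ terms. Consider a term in which the average of $j$ over the bundles is at most $\lambda/2$. For the other terms we exchange rows and columns, and $j$ and $\lambda-j$.

Take the rows as the new sites. By Lemma~\ref{l:rank}, each $T_j$ can be replaced by two nodes, one in each of its rows, joined by $\lceil\lambda+j\log3\rceil\le3\lambda$ wires. The ends of the bundle are connected to these nodes within their own rows. The number of new cross wires is at most
$$\frac{0.51M}\lambda\Big(\lambda+\frac\lambda2\log3+1\Big)\le0.92M.$$
The only other cross wires join cells of one column, and there are at most $1.01M/q$ of them. So there are at most $0.95M$ cross wires, and each row meets at most $4.1M/q$.

Finally, a bundle adds to a row one node of degree at most $5\lambda$ and at most $2\lambda$ dummy nodes. So each row gains weight at most $8M/q$.
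\end{proof}

\begin{corollary}\label{c:rounds}
Fix $\eta>0$, $r\ge1$ and a power of two $q\ge2^{15}$. For large $M$, an $(M,W,q^{-14^r})$-spread network is the sum of at most $2^{\eta M}$ networks, each of which is $(0.95^rM,W+160M,8/q)$-spread and has at most $q$ sites. New nodes have degree bounded in terms of $\eta$, and weight equal to their degree.
\end{corollary}

\begin{proof}
Choose $\lambda\ge100$ with $(\lambda+1)^{20/\lambda}\le2^\eta$. Apply Lemma~\ref{l:round} $r$ times, with grid sides $q^{14^{r-1}},\ldots,q^{14},q$. Each round leaves the network spread enough for the next one, and $\sum_{i\ge0}0.95^i=20$.
\end{proof}

\section{Time and space analysis}\label{s:time}

All numbers that arise have polynomial length, and the space used is bounded by the running time. So we only need to bound the time.

\subsection{Networks with small nodes}

\begin{lemma}\label{l:small}
For all $\varepsilon>0$ and $D$, a network with no dangling wires, maximum degree at most $D$ and total degree at most $W$ can be evaluated in $O^*(2^{\varepsilon W})$ time.
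\end{lemma}

\begin{proof}
Let $\eta=\varepsilon/5$ and $q=2^{15}$, and choose $r$ with $0.95^r\le\eta$. We may assume that $D$ also bounds the degrees of the new nodes in Corollary~\ref{c:rounds}. Make each node a site, with its degree as weight. If $W$ is larger than a constant, the corollary applies with $M=W$. It gives at most $2^{\eta W}$ networks with at most $\eta W$ cross wires each. Every site has total degree at most $8\cdot161W/q\le W/2$.

For each network we try all settings of the cross wires. Once they are fixed, the value is the product of the values of at most $q$ sites, which we compute recursively. The running time $T$ thus satisfies $T(W)\le O^*(2^{2\eta W})\,T(W/2)$, so $T(W)\le2^{4\eta W+o(W)}$.
\end{proof}

\subsection{Networks with large tables}

Write $\ell(t)=\log\log t$. Call a set of nodes {\em $t$-light} if each of them has degree at most $n/\sqrt t$ and their degrees sum to at most $\ell(t)^2n$.

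\begin{lemma}\label{l:light}
Let $h\in\{1,2\}$, let $t_h$ be larger than an absolute constant, and let $\ell(t_1)\ge t_2$ if $h=2$. Suppose that a network with no dangling wires consists of $O_c(n)$ nodes of degree $O_c(1)$ and of a $t_j$-light set $\mathcal L_j$ for each $j\le h$. Given its tables, it can be evaluated in $O^*(2^{4n/\ell(t_h)})$ time.
\end{lemma}

\begin{proof}
We start with the small nodes alone and add the sets $\mathcal L_j$ one at a time. Wires to nodes not yet added are dangling. Call a network {\em $t$-ready} if it has at most $n$ cross wires and each site meets at most $n/\sqrt t$ cross or dangling wires.

First make each small node a site, with its degree as weight. Corollary~\ref{c:rounds}, with $M=W=O_c(n)$ and large enough constants $r$ and $q$, writes this network as a sum of $t_1$-ready networks.

Suppose that we have a $t_j$-ready network, and put $t=t_j$ and $\ell=\ell(t)$. Add each node of $\mathcal L_j$ as a new site, with its degree as weight. Reset the weight of every other node to the number of its dangling wires. The result is $(2\ell^2n,2\ell^2n,1/\sqrt t)$-spread. Let $q$ be the least power of two with $q\ge\log t=2^\ell$, and let $r$ be least with $0.95^r\le1/(2\ell^3)$. Then $14^r=\ell^{O(1)}$, so for large $t$
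$$q^{14^r}=2^{\ell^{O(1)}}\le\sqrt t,$$
and Corollary~\ref{c:rounds} applies. Each resulting network has at most $n/\ell$ cross wires. Each site meets at most $8n/(q\ell)$ of them and has weight at most $8\cdot322\,\ell^2n/q$. Both bounds are below $n/(2\ell)$. Hence every site meets at most $n/\ell$ cross or dangling wires, and its nodes from $\mathcal L_j$ have total degree at most $n/\ell$. If $j<h$, the network is therefore $t_{j+1}$-ready.

Now let $\ell=\ell(t_h)$. We choose $\eta$ so small that all these steps together produce at most $2^{n/\ell}$ networks. For each of them we try the at most $2^{n/\ell}$ settings of the cross wires, and evaluate the sites separately. Within a site we try the at most $2^{n/\ell}$ settings of the wires at nodes of $\mathcal L_h$.

What remains of the site has $O_c(n)$ nodes of degree $O_c(1)$ and, if $h=2$, a $t_1$-light set. We evaluate it in $O^*(2^{n/\ell})$ time. For $h=1$ this is Lemma~\ref{l:small}. For $h=2$ it is the case $h=1$, since $\ell(t_1)\ge t_2\ge4\ell$.
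\end{proof}

\begin{lemma}\label{l:sum}
Let $s$ be larger than an absolute constant, and let $t$ be large in terms of $s$ and a constant $\kappa$. Consider a bucket sum with at most $\kappa$ $t$-bucket systems on at most $\kappa n$ items each, and at most one $s$-bucket system on $n$ items. It can be evaluated in $O^*(2^{O(n/\log\log s)})$ time.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{l:compile} to every system. The number of ways to choose one circuit for each system is $O^*(2^{O(n/\log s+\kappa^2n/\log t)})$, which is $O^*(2^{O(n/\log s)})$.

For each choice, combine these circuits with the circuit of the bucket sum, and turn the result into a network. Every gate becomes a node whose $0/1$ table checks it, and values are copied along chains of equality nodes of degree at most three. Further nodes force all circuits to accept. Every table $g_i$ becomes a node that reads $y_i$. Each input extends uniquely to the other wires, so by Lemma~\ref{l:compile} the values of these networks add up to the value of the bucket sum.

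By Point~\ref{p:len} of Lemma~\ref{l:compile}, the tables of the $t$-bucket systems have degrees $O(\kappa n\log t/t)$ and total degree $O(\kappa^2n\log\log t)$. So they form a $t$-light set. In the same way the tables of the $s$-bucket system form an $s$-light set. Lemma~\ref{l:light} applies with $t_1=t$ and $t_2=s$.
\end{proof}

Putting the reductions together with this bound gives our result.

\begin{theorem}\label{t:main}
Each of the following can be computed by a deterministic algorithm in $2^{o(n)}$ time:
\begin{enumerate}
\item the treewidth and an optimal tree decomposition of a graph with $n$ vertices;
\item the number of linear extensions of a poset with $n$ elements;
\item the number of $b$-orderings of a connected graph with $n$ vertices, for any given $b$.
\end{enumerate}
\end{theorem}

\begin{proof}
Fix $\varepsilon>0$. Choose $s$ so that the bound of Lemma~\ref{l:sum} is $O^*(2^{\varepsilon n/3})$, and choose $d$ with $(8d+3)^{1/d}\le2^{\varepsilon/3}$. Put $\kappa=\max\{2^{4s},4d+1\}$ and choose $t$ as Lemma~\ref{l:sum} requires. By Lemmas~\ref{l:le}, \ref{l:bw} and~\ref{l:tw}, all three numbers can be computed in $O(2^{\varepsilon n})$ time. For treewidth we try every $k$, and small instances are solved by brute force.

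To find a decomposition, take a positive bucket sum from Lemma~\ref{l:tw} and fix its input bits one at a time, keeping the value positive. This yields a placement and the buckets. We recover the schedules and the decompositions of the good components by dynamic programming, and assemble them as in Lemma~\ref{l:cert}.

All constants are computable from $\varepsilon$. Running the algorithms for $\varepsilon=1,\frac12,\ldots,\frac1n$ in parallel until one of them stops gives a single algorithm with running time $2^{o(n)}$.
\end{proof}

\end{document}
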